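\documentclass[10pt]{amsart}
\usepackage{amssymb,latexsym,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary A'}
\newtheorem*{corB}{Corollary B'}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{question}{Question}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\OO{\mathcal{O}}
\def\Lip{\operatorname{Lip}}

\begin{document}

\title[Disjointness for translation flows]
{Incommensurable periods and disjointness of directions on every
translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every translation surface the flows in almost every
pair of directions are spectrally singular, and that their product is
uniquely ergodic. This answers a question of Chaika and Forni, and
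removes the genericity assumption on the surface from a theorem of
Chaika and Hubert. It follows that, on every translation surface, the
circles around any regular point equidistribute along a set of radii of
density one. We also show that any given ergodic flow is disjoint from
the translation flow in almost every direction.
\end{abstract}

\maketitle

\section{Statement of the Results}

In all that follows $X$ is a translation surface of area one, and
$\phi^\theta$ is the unit speed flow on $X$ in the direction
$(\sin\theta,\cos\theta)$. Nothing is assumed about the genus of $X$ or
about its $SL(2,\R)$-orbit closure. We will show that, for almost every
pair $(\theta,\theta')$, the flows $\phi^\theta$ and $\phi^{\theta'}$
have no spectrum in common apart from the constants. In particular, two
particles moving in these directions are asymptotically independent,
wherever they start.

Two earlier theorems point in this direction. Chaika and Hubert
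\cite{CH} proved that almost every pair of directional flows is
disjoint, provided that the surface is typical in its Teichm\"uller disc.
This says nothing about a prescribed surface, such as the unfolding of a
given rational polygon. Chaika and Forni \cite[Theorem 1.2]{CF} proved
that on \emph{every} surface the product
$\phi^\theta\times\phi^{\theta'}$ is ergodic for almost every pair. They
asked \cite[Question 1.5]{CF} whether, on every surface, this product is
in fact uniquely ergodic, and whether the two flows are spectrally
singular. We answer both parts affirmatively.

Some terminology is needed for the statements.

A \emph{translation surface} is a closed connected surface with a finite
nonempty set $\Sigma$ of \emph{singularities} and, outside $\Sigma$, an
atlas whose transition maps are translations. Each singularity is a cone
point whose angle is a multiple of $2\pi$; the angle $2\pi$ is allowed.
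Surfaces with the same list of cone angles form a \emph{stratum}. A
trajectory stops when it meets $\Sigma$. A \emph{saddle connection} is a
straight segment that meets $\Sigma$ exactly at its endpoints, and a
\emph{cylinder} is a maximal open annulus of parallel closed trajectories.
The vector in $\R^2$ described by a saddle connection, or by a closed
trajectory of a cylinder, is its \emph{holonomy}. All our surfaces have
area one. See \cite{MT} for background.

The \emph{spectral measure} of a vector $f$ under a unitary group $(U_t)$
is the measure $\sigma_f$ on $\R$ such that
$$
\langle U_tf,f\rangle=\int e^{2\pi i\lambda t}\,d\sigma_f(\lambda).
$$
For the group $U_tf=f\circ\phi^\theta_t$ on $L^2(X)$ we denote it by
$\sigma^\theta_f$. Two probability preserving flows are \emph{spectrally
singular} if $\sigma_f\perp\sigma_g$ whenever $f$ and $g$ are functions of
mean zero on the first and on the second space. They are \emph{disjoint}
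if the product measure is their only joining. Spectrally singular flows
are disjoint \cite{HP}. We write $\|\mu\|$ for the total variation of a
signed measure $\mu$.

\medskip

The question of Chaika and Forni is the case $k=2$, $X_1=X_2$ of our
first theorem.

\begin{thmA}
Let $X_1,\dots,X_k$ be translation surfaces, not necessarily distinct.
For almost every $(\theta_1,\dots,\theta_k)$ the following holds.
\begin{enumerate}
\item[(a)] The flows $\phi^{\theta_i}$ on $X_i$ are pairwise spectrally
singular.
\item[(b)] Their product is uniquely ergodic. More precisely, if each
$p_i\in X_i$ has an infinite forward trajectory under $\phi^{\theta_i}$,
then the forward orbit of $(p_1,\dots,p_k)$ is equidistributed with
respect to the product of the area measures.
\end{enumerate}
\end{thmA}

By unfolding, Theorem A applies to the billiard in every rational polygon.
It also gives the following statement, which was obtained in \cite{CH}
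for the typical surfaces considered there.

\begin{corA}
For every $X$ and every $p\in X\setminus\Sigma$ there is a set
$Z\subset(0,\infty)$ of density one such that, for all continuous $f$,
$$
\lim_{t\to\infty,\ t\in Z}\ \frac1{2\pi}\int_0^{2\pi}
f(\phi^\theta_t(p))\,d\theta=\int_Xf .
$$
\end{corA}

We deduce Theorem A from a more general fact: no piece of spectrum is
shared by a positive measure set of directions.

\begin{thmB}
Let $\sigma$ be a finite Borel measure on $\R$ with $\sigma(\{0\})=0$.
Then, for almost every $\theta$, we have $\sigma^\theta_f\perp\sigma$ for
all $f\in L^2(X)$.
\end{thmB}

When $\sigma$ is a Dirac mass, Theorem B is \cite[Theorem 1.3]{CF}. We use
that result for the atoms of $\sigma$; what is new here is the continuous
part. Taking for $\sigma$ the maximal spectral type of an ergodic flow on
the functions of mean zero, we get:

\begin{corB}
Let $S$ be an ergodic flow on a standard probability space. For almost
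every $\theta$, the flows $S$ and $\phi^\theta$ are spectrally singular,
hence disjoint.
\end{corB}

Corollary B' is a counterpart of Chaika's theorem \cite{C} that every
ergodic transformation is disjoint from almost every interval exchange.
There all the length parameters are chosen at random. Here the surface is
fixed and only the direction varies.

The continuous part of Theorem B comes from the next result. It says that
a spectral measure cannot stay close to a fixed continuous measure, even
on average over a very short interval of directions.

\begin{thmC}
There is $\eps=\eps(X)>0$ with the following property. If $f$ is a
Lipschitz function on $X$ with $\|f\|_{L^2}=1$, $\sigma$ is a non-atomic
probability measure on $\R$ with compact support, and $J$ is an interval
with $0<|J|\le1$, then
$$
\frac1{|J|}\int_J\|\sigma^\theta_f-\sigma\|\,d\theta>\eps .
$$
\end{thmC}

The proof is built on the idea with which Abdenur, Avila and Bochi
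\cite{AAB} showed that generic homoclinic classes are topologically
mixing. An obstruction to mixing forces the periods of closed orbits to be
commensurable, and a generic choice makes them incommensurable. In
spectral terms, a cylinder of period $\Pi$ can only carry frequencies from
one coset of $\Pi^{-1}\Z$. So if the periods do not lie in a discrete
subgroup of $\R$, at most one frequency is carried by all cylinders.

In our setting the system cannot be perturbed, and the directions that
contain cylinders form a null set. We get around both difficulties by
magnifying a short interval of directions together with a short interval
of frequencies. If Theorem C fails, the limit is a new surface, with
vectors whose spectral measure is exactly the same in \emph{all}
non-horizontal directions, those of cylinders included. A generic choice
of the direction around which we magnify makes the periods of the limit
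surface incommensurable. This leaves room for only one such vector up to
scalars, whereas a non-atomic $\sigma$ produces two orthogonal ones.

The use of closed orbits to constrain the spectrum of translation flows
goes back to Katok \cite{K}, and cylinders are used to prove singularity
of the spectrum in \cite{CFKU}. Twisted ergodic integrals and their
renormalization were developed by Bufetov and Solomyak \cite{BS} and by
Forni \cite{F}, although no estimate from those papers is needed below.

Our argument is by compactness and gives no rate. In particular it does
not decide the following:

\begin{question}
Can one always take $Z=(0,\infty)$ in Corollary A'?
\end{question}

Section 2 recalls the results that we quote, establishes four lemmas, and
then proves Theorems C, B and A, in this order.

\section{The Proofs}

The group $SL(2,\R)$ acts on each stratum by postcomposition with the
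charts. Put $h_u(x,y)=(x+uy,y)$. We rely on five known facts.

\begin{enumerate}
\item[(F1)] \cite{KMS} On any translation surface, for almost every
$\theta$, the flow $\phi^\theta$ is ergodic and each of its infinite
forward trajectories is equidistributed.

\item[(F2)] \cite[Theorem 1.3]{CF} For any translation surface and any
$\lambda\ne0$, the set of $\theta$ such that $\lambda$ is an eigenvalue of
$\phi^\theta$ has measure zero.

\item[(F3)] \cite{V} There are $L_0,a_0>0$, depending only on the stratum,
such that every surface has a cylinder of circumference at most $L_0$ and
area at least $a_0$.

\item[(F4)] \cite[Theorem 6.3]{MW} There are $C_0,\kappa,\rho_0>0$,
depending only on the stratum, with the following property. Let $Y$ be a
surface and $I$ a bounded interval. Suppose that every saddle connection of
$Y$ has length at least $\rho_0$ on $h_uY$ for some $u\in I$. Then, for all
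$\eta>0$, the set of $u\in I$ for which $h_uY$ has a saddle connection
shorter than $\eta$ has measure at most $C_0\eta^\kappa|I|$.

\item[(F5)] (See \cite{MT}.) A sequence $Y_j$ in a stratum, with the
lengths of saddle connections bounded away from zero, has a subsequence
converging to a surface $Y$ in the stratum. Along it, given a triangulation
of $Y$ by saddle connections, there are homeomorphisms $\Psi_j:Y\to Y_j$
that preserve singularities, are affine on each triangle, and have
derivatives tending to the identity.
\end{enumerate}

On a surface $Y$, let $F^s$ be the flow with velocity $(s,1)$. We call $s$
the \emph{slope} of this direction. A non-horizontal cylinder $A$ consists
of closed orbits of $F^s$ for one value of $s$. Their \emph{period}
$\Pi(A)$ is the absolute value of the vertical component of the holonomy.

\begin{lemma}\label{l.periods}
Suppose that $Y$ has no horizontal saddle connection.
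\begin{enumerate}
\item[(a)] The periods of the cylinders of $Y$ are not contained in any
discrete subgroup of $\R$.
\item[(b)] If $s_0$ is not the slope of a saddle connection, there are
cylinders of area at least $a_0$ whose slopes tend to $s_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cylinder is bounded by saddle connections parallel to it, so no cylinder
of $Y$ is horizontal. Applying (F3) to $\mathrm{diag}(1/n,n)\,Y$ gives a
cylinder of $Y$ with $0<\Pi(A)\le L_0/n$. This proves (a).

Applying (F3) to $\mathrm{diag}(n,1/n)\,h_{-s_0}Y$ gives a cylinder of $Y$
of area at least $a_0$ whose holonomy satisfies $|x_n-s_0y_n|\le L_0/n$.
There are finitely many cylinders of bounded circumference, and none has
slope $s_0$. Hence $|y_n|\to\infty$ and $x_n/y_n\to s_0$.
\end{proof}

Fix a triangulation of $Y$ by saddle connections. A \emph{twist} is a
function $\zeta$ from the co-oriented edges to the unit circle which is
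inverted when the co-orientation is reversed. It defines, for each $s$, a
unitary group on $L^2(Y)$:
$$
V^s_tH(p)=\zeta(e_1)\cdots\zeta(e_n)\,H(F^s_t(p)),
$$
where $e_1,\dots,e_n$ are the edges crossed on the way from $p$ to
$F^s_t(p)$. Write $V^s_t=e^{2\pi itD^s}$ with $D^s$ self-adjoint.

For fixed $s$ and $t$ and almost every $p$, the list of edges does not change
under a small change of $s$. By dominated convergence for continuous $H$, and
then by density, the map $s\mapsto V^s_t$ is strongly continuous. The same is
true of the untwisted groups.

Let $A$ be a cylinder of slope $s$. Multiplication by $\one_A$ commutes with
$V^s_t$. All closed orbits in $A$ cross the same edges, so $V^s_{\Pi(A)}$
acts on $L^2(A)$ as a scalar $\zeta(A)$. Thus every vector in $L^2(A)$ has
its spectral measure carried by the countable set
\begin{equation}\label{e.coset}
\Lambda_A=\{\lambda\in\R:\ e^{2\pi i\lambda\Pi(A)}=\zeta(A)\}.
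\end{equation}

\begin{definition}
A \emph{steady family} is a continuous map $s\mapsto H^s$ from $\R$ to the
unit sphere of $L^2(Y)$ such that the spectral measure of $H^s$ under $V^s$
does not depend on $s$.
\end{definition}

Incommensurability of the periods makes steady families essentially unique:

\begin{lemma}\label{l.steady}
Suppose that $Y$ has no horizontal saddle connection. If $H_0$ and $H_1$ are
steady families for the same twist, then
$|\langle H^s_0,H^s_1\rangle|=1$ for almost every $s$.
\end{lemma}

\begin{proof}
Let $H$ be a steady family, with spectral measure $m$. We first note that
$s\mapsto b(D^s)H^s$ is continuous for every bounded Borel function $b$. If
$b$ is a trigonometric polynomial, this follows from the strong continuity of
$s\mapsto V^s_t$. Trigonometric polynomials are dense in $L^2(m)$, and
$\|b(D^s)H^s\|=\|b\|_{L^2(m)}$ for all $s$. So the general case is a uniform
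limit of that one.

\emph{The measure $m$ is purely atomic.} Let $b$ be the indicator of the
complement of the set of atoms of $m$, and let $C^s=b(D^s)H^s$. If $A$ is a
cylinder of slope $s$, the spectral measure of $\one_AC^s$ is dominated by
that of $C^s$, which has no atoms. It is also carried by $\Lambda_A$. Hence
$\one_AC^s=0$.

By (F1), choose $s_0$ such that $F^{s_0}$ is ergodic and $s_0$ is not the
slope of a saddle connection. Let $A_n$ be cylinders as in
Lemma~\ref{l.periods}(b), with slopes $s_n\to s_0$. Since $\one_{A_n}$ is
$F^{s_n}$-invariant, any weak-$*$ limit of $\one_{A_n}$ in $L^\infty$ is
$F^{s_0}$-invariant. It is therefore a constant, and this constant is at
least $a_0$. Consequently
$$
a_0\|C^{s_0}\|^2\le\limsup_n\int_{A_n}|C^{s_0}|^2
=\limsup_n\int_{A_n}|C^{s_0}-C^{s_n}|^2=0,
$$
and $m$ has no continuous part.

\emph{Every atom $\lambda$ of $m$ belongs to $\Lambda_A$ for every cylinder
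$A$.} Let $E^s=\one_{\{\lambda\}}(D^s)H^s$. This is an eigenvector of $V^s$,
so $|E^s|$ is $F^s$-invariant. By (F1),
$|E^s|=m(\{\lambda\})^{1/2}$ almost everywhere on $Y$, for almost every $s$.
By continuity this holds for every $s$. If $A$ has slope $s$, then
$\one_AE^s$ is a nonzero eigenvector in $L^2(A)$, and so
$\lambda\in\Lambda_A$.

Now let $\lambda$ and $\lambda'$ be atoms of the spectral measures of $H_0$
or $H_1$. By \eqref{e.coset}, $(\lambda-\lambda')\Pi(A)\in\Z$ for every
cylinder $A$. Lemma~\ref{l.periods}(a) forces $\lambda=\lambda'$. Thus
$H^s_0$ and $H^s_1$ are eigenvectors of $V^s$ with the same eigenvalue. The
functions $|H^s_0|$, $|H^s_1|$ and $H^s_0\overline{H^s_1}$ are then
$F^s$-invariant. When $F^s$ is ergodic they are constants of modulus one.
\end{proof}

\medskip

Our next task is to choose the interval of frequencies to be magnified. A
non-atomic measure may consist, at every small scale, of one heavy cluster
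and some much lighter ones. To detect the light ones we work with two
multipliers, normalized separately. Let
$$
W(x)=(1+x^2/2)^{-2},\qquad \check\xi(x)=\int\xi(t)e^{2\pi ixt}\,dt .
$$
Fix once and for all a smooth function $\psi$, supported in $(-1,1)$, with
\begin{equation}\label{e.psi}
e^{-x^2/2}\le|\check\psi(x)|^2+W(x)/8\qquad\text{for all }x\in\R .
\end{equation}
Such a function exists. Indeed $W/8$ dominates the Gaussian outside a compact
interval, and a nonnegative bump of integral $2$ with small support has
$|\check\psi|\ge1$ on that interval.

\begin{lemma}\label{l.scale}
Let $\sigma$ be a non-atomic probability measure supported in $[-R,R]$. Let
$\eps>0$ and $M>2$, and let $\nu$ be a positive measure with
$\|\nu\|\le\eps$. Then there are $\tau\in[-R-1,R+1]$, $T\ge\sqrt M$ and real
affine functions $\ell_i(x)=\alpha_i+\beta_ix$, $i=0,1$, such that, with
$x=T(\lambda-\tau)$:
\begin{enumerate}
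\item[(i)] $\ell_0(x)$ and $\ell_1(x)$ are orthonormal for the measure
$|\check\psi(x)|^2\,d\sigma(\lambda)$;
\item[(ii)] $\int\ell_i(x)^2W(x)\,d\sigma(\lambda)\le8$ and
$\int\ell_i(x)^2W(x)\,d\nu(\lambda)\le4\eps$;
\item[(iii)] $\alpha_i^2+\beta_i^2\le T^2/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(x)=e^{-x^2/2}$ and $K(x)=(1+x^2/2)^{-1}$, so that $G'=-xG$, $K'=-xW$
and $W\le K$. Let $\mu=\sigma/4+\nu/(4\eps)$, so that $\|\mu\|\le1/2$. For
$\tau\in\R$ and $r>0$ put
$$
\Phi(\tau,r)=\int G\Big(\frac{\lambda-\tau}r\Big)d\sigma(\lambda)
-\int K\Big(\frac{\lambda-\tau}r\Big)d\mu(\lambda)-Mr^2 .
$$
We have $\int G-\frac12\int K=\sqrt{2\pi}-\pi/\sqrt2>1/4$. Hence, for small
$r$,
$$
\int_{-R-1}^{R+1}\Phi(\tau,r)\,d\tau\ge r/4-(2R+2)Mr^2>0,
$$
and $\sup\Phi>0$. If $\Phi(\tau,r)>0$, then $Mr^2<1$. Also $|\tau|\le R+1$,
since otherwise the first integral would be at most
$e^{-1/(2r^2)}\le2r^2<Mr^2$. Finally, as $\sigma$ has no atoms, the first
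integral tends to $0$ with $r$, uniformly in $\tau$. So $\Phi$ attains its
maximum at some point $(\tau,r)$. Set $T=1/r$ and $x=T(\lambda-\tau)$.

Consider the signed measure $d\varpi=G(x)\,d\sigma-W(x)\,d\mu$. The three
relations $\Phi>0$, $\partial_\tau\Phi=0$ and $r\,\partial_r\Phi=0$ give
$$
\int d\varpi\ge Mr^2,\qquad\int x\,d\varpi=0,\qquad
\int x^2\,d\varpi=2Mr^2 .
$$
Therefore $\int\ell^2\,d\varpi\ge Mr^2(\alpha^2+\beta^2)$ for every real
affine function $\ell(x)=\alpha+\beta x$. Using \eqref{e.psi} and the
definition of $\mu$, we obtain
$$
\frac18\int\ell^2W\,d\sigma+\frac1{4\eps}\int\ell^2W\,d\nu
+\frac M{T^2}(\alpha^2+\beta^2)\le\int\ell^2|\check\psi|^2\,d\sigma .
$$
The right side is thus a positive definite quadratic form in $\ell$. Any
orthonormal basis $\ell_0,\ell_1$ for it satisfies (i)--(iii).
\end{proof}

The directions are magnified by the Teichm\"uller flow. For $T\ge1$, let
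$X_{\theta,T}$ be the image of $X$ under the linear map
$$
(x,y)\mapsto\big(T(x\cos\theta-y\sin\theta),\
T^{-1}(x\sin\theta+y\cos\theta)\big).
$$
It has the same points and the same area measure as $X$, and
$t\mapsto\phi^\theta_{Tt}$ is its unit speed vertical flow. The following
lemma provides the generic choice that will make Lemma~\ref{l.periods}
applicable to the limit.

\begin{lemma}\label{l.generic}
There are numbers $\eta_n\in(0,1]$, $n\ge1$, with the following property. Let
$J$ be an interval with $0<|J|\le1$, let $N\ge1$, and let $T$ be large enough.
Then for all $\theta\in J$ outside a set of measure $|J|/4$, and all $n\le N$,
the surface $X_{\theta,T}$ has no saddle connection with holonomy in
$(-n,n)\times(-\eta_n,\eta_n)$.
\end{lemma}

\begin{proof}
The constants below depend only on the stratum, so we may rotate $X$ and
assume $J\subset[-1/2,1/2]$. With $u=\tan\theta$,
$$
X_{\theta,T}=\begin{pmatrix}\cos\theta&0\\T^{-2}\sin\theta&1/\cos\theta
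\end{pmatrix}h_{-T^2u}\,X_{0,T},
$$
and the first matrix stays in a compact subset of $SL(2,\R)$. If $(x,y)$ is
the holonomy of a saddle connection of $X$, then $\sup_{u\in\tan J}|x-uy|$ is
bounded below by a positive constant that depends only on $X$ and $J$. So for
$T\ge T_0(J)$ the hypothesis of (F4) holds for $X_{0,T}$ and the interval
$-T^2\tan J$. It follows that, for such $T$ and all $\eta>0$, the proportion
of $\theta\in J$ for which $X_{\theta,T}$ has a saddle connection shorter than
$\eta$ is at most $C_1\eta^\kappa$. Here $C_1$ depends only on the stratum.

Choose $\eta_n$ with $C_1(2n\eta_n)^{\kappa/2}\le2^{-n-2}$. A saddle
connection of $X_{\theta,T}$ with holonomy in
$(-n,n)\times(-\eta_n,\eta_n)$ is shorter than $(2n\eta_n)^{1/2}$ on
$X_{\theta,T'}$, where $T'=T(\eta_n/n)^{1/2}$. It remains to take $T$ so large
that $T'\ge T_0(J)$ for all $n\le N$, and to sum over $n$.
\end{proof}

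\medskip

One remark on measurability will be used several times. The map
$\theta\mapsto\sigma^\theta_f$ is weakly continuous, because its Fourier
transform is continuous in $\theta$. So for any finite measure $\sigma$ and
any bounded continuous $g\ge0$, the function
$\theta\mapsto\int g\,d|\sigma^\theta_f-\sigma|$ is lower semicontinuous.

With these tools in hand we turn to the main argument.

\begin{proof}[Proof of Theorem C]
Suppose that the theorem is false. Then for each $j\ge1$ there are $f_j$,
$\sigma_j$ and $J_j$ as in the statement such that the measure
$$
\nu_j=\frac1{|J_j|}\int_{J_j}|\sigma^\theta_{f_j}-\sigma_j|\,d\theta
$$
has mass at most $j^{-2}$. We will construct two orthogonal steady families,
in contradiction with Lemma~\ref{l.steady}.

\smallskip
\emph{Step 1: the limit surface.} Apply Lemma~\ref{l.scale} to $\sigma_j$ and
$\nu_j$, with $\eps=j^{-2}$ and a large number $M_j$. This gives $\tau_j$,
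$T_j$, $\ell_{j,0}$ and $\ell_{j,1}$. Since $T_j\ge\sqrt{M_j}$, we can take
$M_j$ so large that
\begin{equation}\label{e.M}
\Lip(f_j)\le\sqrt{M_j}/j,\qquad|\tau_j|\le T_j,\qquad j/T_j^2\le|J_j|/8,
\end{equation}
and that Lemma~\ref{l.generic} applies to $J=J_j$, $N=j$ and $T=T_j$. In
integrals over $\lambda$, the letter $x$ stands for $T_j(\lambda-\tau_j)$.
Define
$$
E_j(\theta)=\sum_{i=0,1}\int\ell_{j,i}(x)^2W(x)\,
d|\sigma^\theta_{f_j}-\sigma_j|(\lambda).
$$
By Lemma~\ref{l.scale}(ii), the mean of $E_j$ over $J_j$ is at most $8j^{-2}$.

Discard from $J_j$ the points within $j/T_j^2$ of its endpoints, and the
exceptional set of Lemma~\ref{l.generic}. What remains has measure at least
$|J_j|/2$. By Fubini's theorem and Markov's inequality, it contains a point
$\theta_j$ with
$$
E_j(\theta_j)+\int_{-j}^jE_j(\theta_j+s/T_j^2)\,ds\le96/j .
$$
In particular, for large $j$ and $i=0,1$,
\begin{equation}\label{e.bound}
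\int\ell_{j,i}(x)^2W(x)\,d\sigma^{\theta_j}_{f_j}(\lambda)\le9 .
\end{equation}
From now on we pass to subsequences without changing notation. We may assume
that
\begin{equation}\label{e.error}
E_j(\theta_j+s/T_j^2)\to0\qquad\text{for almost every }s\in\R .
\end{equation}

The surfaces $Y_j=X_{\theta_j,T_j}$ have no saddle connection shorter than
$\eta_1$. By (F5) we may assume that they converge to a surface $Y$. Fix a
triangulation of $Y$ and maps $\Psi_j$ as in (F5). A saddle connection of $Y$
persists on $Y_j$ for large $j$, with converging holonomy. Hence none has
holonomy in $(-n,n)\times(-\eta_n,\eta_n)$, for any $n$. In particular,
\emph{$Y$ has no horizontal saddle connection}.

\smallskip
\emph{Step 2: twisted integrals.} Put $\omega_j=T_j\tau_j$ and
$$
F^{j,s}_t=\phi^{\theta_j+s/T_j^2}_{T_jt}.
$$
On $Y_j$ this flow has velocity
$\big(T_j^2\sin(s/T_j^2),\,\cos(s/T_j^2)\big)$, which tends to $(s,1)$. For
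bounded $s$ we have, by \eqref{e.M},
\begin{equation}\label{e.cos}
1-\cos(s/T_j^2)=O(T_j^{-4}),\qquad
\omega_j\big(1-\cos(s/T_j^2)\big)\to0 .
\end{equation}

In Steps 2 and 3 we fix $i\in\{0,1\}$ and write
$\ell_{j,i}(x)=\alpha_j+\beta_jx$. For $\xi\in C_c^\infty(\R)$ let
$$
h^s_j[\xi](p)=\int\Big(\alpha_j\xi(t)+\frac{\sqrt{-1}}{2\pi}\,
\beta_j\xi'(t)\Big)\,e^{-2\pi\sqrt{-1}\,\omega_jt}\,
f_j(F^{j,s}_t(p))\,dt .
$$
This is defined whenever the trajectory of $p$ exists for all times in the
support of $\xi$. To lighten the formulas we write
$\mathrm{e}(z)=e^{2\pi\sqrt{-1}\,z}$. In the functional calculus of the flow
in the direction $\theta_j+s/T_j^2$, the function $h^s_j[\xi]$ is the image of
$f_j$ under the multiplier $\ell_{j,i}(x)\check\xi(x)$. Moreover,
\begin{equation}\label{e.shift}
h^s_j[\xi](F^{j,s}_u(p))=\mathrm{e}(\omega_ju)\,h^s_j[\xi(\cdot-u)](p).
\end{equation}

A path in $Y_j$ with horizontal variation $O(1)$ and vertical variation
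$O(T_j^{-4})$ has length $O(1/T_j)$ in $X$. By Lemma~\ref{l.scale}(iii),
$|\alpha_j|+|\beta_j|=O(T_j/\sqrt{M_j})$. Together with \eqref{e.M} this
gives:

\begin{enumerate}
\item[($*$)] If, in the integral defining $h^s_j[\xi](p)$, each point
$F^{j,s}_t(p)$ is moved along a path with horizontal variation $O(1)$ and
vertical variation $O(T_j^{-4})$, then the integral changes by $O(1/j)$.
\end{enumerate}

We claim that for every $\xi$ and every $S>0$ there is a constant $C$ such
that, for large $j$,
\begin{equation}\label{e.sup}
|h^s_j[\xi](p)|\le C\qquad\text{for all }|s|\le S
\text{ and all $p$ where it is defined.}
\end{equation}

Since $Y_j\to Y$, there is $d>0$ such that every ball of radius $3d$ in $Y_j$
is isometric to a ball in a Euclidean cone of angle at least $2\pi$. Let
$\rho=d/(4S+4)$. The map $\xi\mapsto h^s_j[\xi]$ is linear. Using a partition
of unity and \eqref{e.shift}, we may assume that the convex hull of the support
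of $\xi$ is an interval centered at $0$ and contained in $[-\rho,\rho]$. The
piece of trajectory involved then stays within distance $d/4$ of $p$.

This piece lies on the diameter of an open Euclidean half-disc of radius $d$,
centered at $p$, that contains no singularity: take the side facing away from
the apex of the cone, or either side if the diameter points at the apex. Use
horizontal and vertical coordinates $(a,b)$ on the half-disc, with origin at
$p$. For large $j$ it contains one of the two rectangles
$$
\pm[d/2,3d/4]\times[-\rho,\rho].
$$
Let $\chi(a)$ be a fixed nonnegative bump of integral one supported in the
base of that rectangle. Define a smooth function on $Y_j$, supported in the
rectangle, by
$$
\Xi(a,b)=\chi(a)\,\overline{\xi(b)}\,\mathrm{e}(\omega_jb).
$$
Let $D$ be the self-adjoint operator on $L^2(Y_j)$ defined by
$\mathrm{e}(tD)g=\mathrm{e}(-\omega_jt)\,g\circ F^{j,0}_t$. Its spectral
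variable is $x$, and it acts on smooth functions supported away from $\Sigma$
as $(2\pi\sqrt{-1})^{-1}\partial_b-\omega_j$.

By \eqref{e.cos} and ($*$), we may replace $F^{j,s}_t(p)$ by the point $(a,t)$
of the rectangle. Averaging over $a$ with the weight $\chi$ gives
$$
h^s_j[\xi](p)=\langle f_j,\ell_{j,i}(D)\,\Xi\rangle+O(1/j).
$$
Since $W^{-1/2}(x)=1+x^2/2$, the spectral theorem and \eqref{e.bound} yield
$$
|\langle f_j,\ell_{j,i}(D)\,\Xi\rangle|
\le\big\|\ell_{j,i}(D)W^{1/2}(D)f_j\big\|\,\big\|(1+D^2/2)\,\Xi\big\|
\le3\,\big\|(1+D^2/2)\,\Xi\big\| .
$$
The last norm depends only on $\chi$ and $\xi$, because $D$ annihilates the
factor $\mathrm{e}(\omega_jb)$. This proves \eqref{e.sup}.

\smallskip
\emph{Step 3: the limit vectors.} On each open triangle of $Y_j$, that is, on
the image under $\Psi_j$ of an open triangle of $Y$, choose a flat chart. Let
$y_j$ be its vertical coordinate. Across a co-oriented edge $e$, the function
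$y_j$ jumps by a constant $c_j(e)$. We may assume that
$\mathrm{e}(\omega_jc_j(e))$ converges for every $e$. The limits define a
twist $\zeta$ on $Y$, which does not depend on $i$. Put
$$
H^s_j=\big(\mathrm{e}(-\omega_jy_j)\,h^s_j[\psi]\big)\circ\Psi_j .
$$

Let $\OO\subset\R\times Y$ be the set of pairs $(s,p)$ such that $p$ lies in an
open triangle and $F^s_t(p)$ is defined for $|t|\le1$. It is open, and each of
its slices $\{s\}\times Y$ has full measure. Fix a point of $\OO$. The
corresponding trajectory runs inside an immersed Euclidean parallelogram, which
persists on $Y_j$ for large $j$. Near that point of $\OO$ we have two
estimates.

First, changing $s$, or moving $\Psi_j(p)$ horizontally, changes $H^s_j(p)$ by
$O(1/j)$. This follows from \eqref{e.cos} and ($*$).

Second, moving $\Psi_j(p)$ by $F^{j,s}_u$ inside its triangle changes
$H^s_j(p)$ by $O(|u|)+o(1)$. Indeed $y_j$ increases by $u\cos(s/T_j^2)$, so by
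\eqref{e.cos} the phase in \eqref{e.shift} cancels up to $o(1)$. Furthermore
$$
\frac{d}{du}\,h^s_j[\psi(\cdot-u)]=-h^s_j[\psi'(\cdot-u)],
$$
which is bounded by \eqref{e.shift} and \eqref{e.sup}.

So the functions $(s,p)\mapsto H^s_j(p)$ are bounded and asymptotically
equicontinuous on compact subsets of $\OO$. By the Arzel\`a--Ascoli argument,
we may assume that they converge locally uniformly on $\OO$ to a continuous
function $H^s(p)$. By \eqref{e.sup}, this function is bounded when $s$ is
bounded. Dominated convergence then shows that $s\mapsto H^s$ is continuous
from $\R$ to $L^2(Y)$.

\smallskip
\emph{Step 4: the limits are steady.} We now restore the index $i$, writing
$h^s_{j,i}$ for $h^s_j[\psi]$ and $H^s_i$ for the limit. Fix $s$ and $t$. For
almost every $p\in Y$ and all large $j$, the $F^{j,s}$-trajectory of duration
$t$ from $\Psi_j(p)$ crosses the same edges $e_1,\dots,e_n$ as the
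$F^s$-trajectory from $p$. Its endpoint, pulled back by $\Psi_j$, tends to
$F^s_t(p)$. Along it, $y_j$ changes by
$t\cos(s/T_j^2)+c_j(e_1)+\dots+c_j(e_n)$. Using \eqref{e.cos}, \eqref{e.sup}
and dominated convergence, we find that for $i,i'\in\{0,1\}$
\begin{align*}
\langle V^s_tH^s_i,H^s_{i'}\rangle
&=\lim_j\ \mathrm{e}(-\omega_jt)\,
\langle h^s_{j,i}\circ F^{j,s}_t,\,h^s_{j,i'}\rangle\\
&=\lim_j\int\mathrm{e}(xt)\,\ell_{j,i}(x)\ell_{j,i'}(x)\,
|\check\psi(x)|^2\,d\sigma^{\theta_j+s/T_j^2}_{f_j}(\lambda).
\end{align*}
The function $|\check\psi|^2/W$ is bounded. So by \eqref{e.error}, for almost
every $s$ and all $t$,
$$
\langle V^s_tH^s_i,H^s_{i'}\rangle
=\lim_j\int\mathrm{e}(xt)\,\ell_{j,i}(x)\ell_{j,i'}(x)\,
|\check\psi(x)|^2\,d\sigma_j(\lambda).
$$
The right side does not involve $s$, and the left side is continuous in $s$.
The identity therefore holds for \emph{every} $s$.

Taking $t=0$ and using Lemma~\ref{l.scale}(i), we see that $H^s_0$ and $H^s_1$
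are orthonormal for every $s$. Taking $i=i'$, we see that the spectral measure
of $H^s_i$ under $V^s$ does not depend on $s$. Thus $H_0$ and $H_1$ are
orthogonal steady families on a surface with no horizontal saddle connection.
This contradicts Lemma~\ref{l.steady}.
\end{proof}

Passing from Theorem C to Theorem B is a matter of separability:

\begin{proof}[Proof of Theorem B]
The atoms of $\sigma$ are countably many and nonzero. By (F2), for almost every
$\theta$ none of them is an atom of any $\sigma^\theta_f$. We may therefore
assume that $\sigma$ is non-atomic and nonzero.

Let $\eps$ be given by Theorem C, and let $\delta=\eps/5$. Let $\mathcal F$ be a
countable dense subset of the unit sphere of $L^2(X)$ consisting of Lipschitz
functions. Consider the compactly supported probability measures that are
absolutely continuous with respect to $\sigma$. As $L^1(\sigma)$ is separable,
they have a countable subset $\mathcal M$ that is dense in total variation. For
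$f\in\mathcal F$ and $m\in\mathcal M$, let
$$
\Theta(f,m)=\{\theta:\ \|\sigma^\theta_f-m\|\le3\delta\}.
$$
This set is closed. If it had positive measure, it would fill a proportion at
least $1-\delta$ of some short interval $J$. The mean of
$\|\sigma^\theta_f-m\|$ over $J$ would be at most $3\delta+2\delta=\eps$,
contrary to Theorem C. So every $\Theta(f,m)$ is a null set.

Suppose now that, for a given $\theta$, some spectral measure of $\phi^\theta$
is not singular with respect to $\sigma$. Applying a spectral projection and
normalizing, we obtain a unit vector $g$ such that $\sigma^\theta_g$ has compact
support and $\sigma^\theta_g\ll\sigma$. Choose $f\in\mathcal F$ and
$m\in\mathcal M$ with $\|f-g\|\le\delta$ and $\|\sigma^\theta_g-m\|\le\delta$.
Since $\|\sigma^\theta_f-\sigma^\theta_g\|\le2\|f-g\|$, we get
$\theta\in\Theta(f,m)$. Hence such $\theta$ lie in a countable union of null
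sets.
\end{proof}

Corollary B' is immediate. The remaining statements follow by Fubini's theorem.

\begin{proof}[Proof of Theorem A]
We argue by induction on $k$, the case $k=1$ being (F1). Let
$\vartheta=(\theta_1,\dots,\theta_{k-1})$, and let $S^\vartheta$ be the product
flow on $X'=X_1\times\dots\times X_{k-1}$.

The set of $(\vartheta,\theta_k)$ for which $S^\vartheta$ and $\phi^{\theta_k}$
are spectrally singular is Borel. Indeed, it is enough to test $g$ and $f$ in
countable dense sets of functions of mean zero on $X'$ and $X_k$. For each such
pair the condition reads
$$
\|\sigma^\vartheta_g-\sigma^{\theta_k}_f\|=\|g\|^2+\|f\|^2,
$$
and the left side is lower semicontinuous in $(\vartheta,\theta_k)$. By
induction, $S^\vartheta$ is ergodic for almost every $\vartheta$. By Corollary
B' and Fubini's theorem, $S^\vartheta$ and $\phi^{\theta_k}$ are spectrally
singular for almost every $(\vartheta,\theta_k)$. Each $\phi^{\theta_i}$ with
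$i<k$ is a factor of $S^\vartheta$, so this proves (a).

For (b), assume in addition that $\vartheta$ satisfies (b) and that $\theta_k$
satisfies (F1). Let $\mu$ be a weak limit of the empirical measures along the
forward orbit of $(p_1,\dots,p_k)$. Its projections to $X'$ and $X_k$ are the
product of the area measures and the area measure. For each $t$, the map
$\phi^{\theta_i}_t$ is defined and continuous outside a finite union of
segments. So the time $t$ map of the product flow is continuous $\mu$-almost
everywhere, and $\mu$ is invariant. Thus $\mu$ is a joining of $S^\vartheta$ and
$\phi^{\theta_k}$. These flows are disjoint, so $\mu$ is the product measure.
\end{proof}

\begin{proof}[Proof of Corollary A']
The forward trajectory of $p$ is infinite in all but countably many directions.
Let $f$ be continuous with mean zero, and let $\mathcal A_tf$ be the circle
average in the statement. Then
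$$
\frac1R\int_0^R|\mathcal A_tf|^2\,dt
=\frac1{4\pi^2}\iint\Big(\frac1R\int_0^R
f(\phi^\theta_t(p))\,\overline{f(\phi^{\theta'}_t(p))}\,dt\Big)
d\theta\,d\theta' .
$$
By Theorem A(b) and dominated convergence, this tends to $0$ as $R\to\infty$.
Let $(f_n)$ be dense in the unit ball of the space of continuous functions of
mean zero. The bounded nonnegative function
$t\mapsto\sum_n2^{-n}|\mathcal A_tf_n|^2$ has Ces\`aro mean zero. It therefore
tends to zero along a set $Z$ of density one, and this set has the required
property.
\end{proof}

\end{document}
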